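\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\te}{\theta}
\newcommand{\vp}{\varphi}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\Si}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\renewcommand{\SS}{\mathbb S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
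\newcommand{\pd}{\partial}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{Vortex tubes of arbitrary shape in steady Euler flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that any finite family of disjoint embedded tori in $\RR^3$ can be deformed, by a diffeomorphism that is small in any H\"older norm of exponent less than one, into a family of structurally stable invariant tori of a Beltrami field that decays at infinity. Every large enough frequency can be used. The tori may be thick, may be nested in any way, and need not bound solid tori. Analytic tori are displaced by a bounded number of wavelengths. One can also prescribe any link of closed vortex lines in the complement, and place a horseshoe in every complementary region. The theorem of Enciso and Peralta-Salas on Kelvin's conjecture dealt with thin tubes with disjoint closures.
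\end{abstract}
\maketitle

\section{Introduction}

A steady flow of an ideal fluid filling $\RR^3$ is a vector field $u$ such that
\[
u\times\curl u=\nabla B\,,\qquad \Div u=0
\]
for some function $B$. The integral curves of $\curl u$ are the \emph{vortex lines}, and a \emph{vortex tube} is a bounded domain whose boundary is an embedded torus made of vortex lines. The steady flows in this paper are \emph{Beltrami fields}, that is, solutions of
\begin{equation}\label{Beltrami}
\curl u=\la u
\end{equation}
for a constant $\la\neq0$, which we call the frequency. Their vortex tubes are the domains bounded by invariant tori of $u$.

Kelvin's question of whether steady flows can carry knotted vortex tubes was answered by Enciso and Peralta-Salas~\cite{EP15}, following their work on vortex lines~\cite{EP12}. They proved that the $\ep$-neighborhoods of finitely many disjoint closed curves become, after a $C^m$-small deformation, vortex tubes of a Beltrami field that decays as $1/|x|$. The thickness $\ep$ must be small, because it is the parameter in which the dynamics on the boundary is expanded, and the frequency is $O(\ep^3)$.

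This theorem has since been transplanted to the 3-torus and the 3-sphere~\cite{EPT}, and the thin tubes have been shown to admit hyperbolic periodic orbits in their interior~\cite{ELP20}. Beltrami fields with horseshoes were found in~\cite{EPR}, and with universal dynamics in~\cite{BFP}. Nondegeneracy conditions for general toroidal domains are introduced in~\cite{ELP21}, where they are verified for generic thin tubes, and the dependence of the boundary dynamics on the domain is studied for harmonic fields in~\cite{Rou}. Very recently, equilibria with nonconstant pressure were constructed in solid tori of any knot type~\cite{EPP}; there the shape of the domain is an output of the construction. To our knowledge, no previous result allows one to prescribe the shape of a general thick tube. Even up to isotopy, we know of no realization theorem for tubes that lie inside one another in an arbitrary way, or for tubes that are not solid tori, such as a ball with a knotted hole drilled through it.

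Our purpose is to remove all these restrictions. Curves, surfaces and diffeomorphisms are assumed smooth. An invariant torus is \emph{quasiperiodic} if the flow on it is, up to reparametrization, conjugate to a Diophantine linear flow; in particular, it is ergodic. It is \emph{structurally stable} if it persists, with a small deformation, under all divergence-free perturbations of the field that are small in $C^k$ on a ball containing it, for some $k$.

\begin{theorem}\label{T.main}
Let $\Si_1,\dots,\Si_n$ be any pairwise disjoint embedded tori in $\RR^3$, and let $L$ be any finite link in their complement. Fix $0<\al<1$ and $\de>0$. For every real $\la$ with $|\la|$ large enough, there are a solution $u$ of~\eqref{Beltrami} in $\RR^3$, with $|D^ju(x)|<C_j/|x|$ for all $j$, and a diffeomorphism $\Phi$ of $\RR^3$, with
\[
\|\Phi-\id\|_{C^{0,\al}(\RR^3)}<\de\,,
\]
such that $\Phi(\Si_1),\dots,\Phi(\Si_n)$ are structurally stable quasiperiodic invariant tori of $u$. Furthermore:
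\begin{enumerate}
\item[(i)] On each side of $\Phi(\Si_i)$, and arbitrarily close to it, there are uncountably many nested quasiperiodic invariant tori, which fill a set of positive measure.
\item[(ii)] Between any two of these tori there are infinitely many closed vortex lines.
\item[(iii)] The components of $\Phi(L)$ are hyperbolic closed vortex lines.
\item[(iv)] Every component of $\RR^3\setminus\bigcup_i\Phi(\Si_i)$ contains a horseshoe of $u$.
\end{enumerate}
If the tori and the link are analytic and an integer $m$ is given, one can arrange that, with $C$ independent of $\la$,
\begin{equation}\label{rate}
\|\Phi-\id\|_{C^j(\RR^3)}\leq C|\la|^{j-1}\,,\qquad 0\leq j\leq m\,.
\end{equation}
\end{theorem}

By rescaling, every configuration of tori and curves is realized up to isotopy at every frequency. Since the only closed surfaces in $\RR^3$ with a nonvanishing tangent field are tori, this settles which finite unions of disjoint closed surfaces can be, up to isotopy, invariant under a Beltrami field with no zeros on them. Property~(iv) gives chaotic vortex lines confined by invariant tori of any prescribed topology, which is the reading of a conjecture of Arnold proposed in~\cite{ELP20}.

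The price of this generality is the norm. The tori we construct are corrugated at the scale of the wavelength, so $\Phi$ is not close to the identity in $C^1$, whereas for thin tubes the deformation in~\cite{EP15} is small in $C^m$. We do not know whether $C^1$-small deformations suffice for general tori. On the other hand, the use of large frequencies is unavoidable, even for approximation in $C^0$ (Proposition~\ref{P.necessary}).

We deduce Theorem~\ref{T.main} from the following result. It shows that prescribing the tori puts almost no constraint on the field away from them.

\begin{theorem}\label{T.relative}
Let $\Si_1,\dots,\Si_n$ be pairwise disjoint analytic tori, and let $K$ be a compact set that is disjoint from them and has connected complement. Fix a neighborhood $U$ of $K$, an integer $m$ and $b>0$. There are constants $\la_0,C$ with the following property. If $\la\geq\la_0$ and $v$ solves~\eqref{Beltrami} in $U$ with $|v|\leq1$, then there is a solution $u$ of~\eqref{Beltrami} in $\RR^3$, with $|D^ju(x)|<C_j/|x|$, such that
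\[
\|u-v\|_{C^m(K)}\leq e^{-b\la}
\]
and $u$ has structurally stable quasiperiodic invariant tori $\Phi(\Si_1),\dots,\Phi(\Si_n)$ satisfying~{\rm(i)} and~{\rm(ii)}. The diffeomorphism $\Phi$ obeys~\eqref{rate} and is the identity at distance greater than $C/\la$ from the tori.
\end{theorem}

Section~\ref{S.strategy} outlines the argument. A planar model is constructed in Section~\ref{S.model}, and the dynamical tools are set up in Section~\ref{S.KAM}. They are combined in Section~\ref{S.local} to treat a single torus. Section~\ref{S.approx} contains a quantitative approximation lemma, and the two theorems are proved in Section~\ref{S.main}. In Section~\ref{S.comment} we show that the frequency must be large.

\section{Strategy of the proof}\label{S.strategy}

We keep the general scheme of~\cite{EP12,EP15}: find a local Beltrami field with the desired invariant sets, prove that they are robust, and approximate it by a global field. In~\cite{EP15} the local field solves a boundary value problem in the tube, whose boundary dynamics is out of reach unless the tube is thin. We use instead a wave that is concentrated near the torus, and our small parameter is the wavelength.

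\medskip\noindent\textbf{Stage 1: A planar model.} If $\De\psi+\mu^2\psi=0$ in the $(X,Z)$-plane, the field with components $(\mu\psi,\psi_Z,-\psi_X)$ in Cartesian coordinates $(s,X,Z)$ is Beltrami and has $\psi$ as a first integral. We look for $\psi$ periodic in $X$, decaying as $Z\to-\infty$ at an exponential rate as large as we please, and with a level curve that runs across the whole period. The level curves of a single decaying mode escape to $Z=+\infty$ along vertical channels. We close them up by ending each channel in a resonant cavity. The idea that a corrugated wall can bind a surface wave is familiar in electromagnetism (see e.g.~\cite{PMG}).

\medskip\noindent\textbf{Stage 2: One torus.} We wrap the model around a given torus, with slowly varying parameters, and correct it to an exact Beltrami field in the enclosed domain. After averaging over the corrugations, its dynamics near the torus converges as $\la\to\infty$ to a fixed Hamiltonian system. The parameters are chosen so that this system has a Diophantine invariant torus with twist, and the KAM theorem applies.

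\medskip\noindent\textbf{Stage 3: Nested tori.} We proceed from the inside out. Extending the field built for the inner tori to a large ball costs a factor $e^{C\la}$. We then choose for the next torus a model that decays so fast that a multiple of the new field dominates the old one near the new torus, and is still negligible near the inner ones.

\section{Evanescent waves with a closed level curve}\label{S.model}

Let $\cC:=\SS^1\times\RR$, with $\SS^1:=\RR/2\pi\ZZ$ and coordinates $(X,Z)$. Fix an interval $I=[3,\mu_1]$ and an integer $J\geq2\mu_1$. For $\mu\in I$ put
\[
\cL:=\pd_X^2+\pd_Z^2+\mu^2\,,\qquad \ka_k:=(k^2-\mu^2)^{1/2}\,,
\]
and let $\cE_\mu$ be the space of real-valued finite sums $\sum_{|k|\geq J}a_ke^{ikX+\ka_kZ}$. These functions solve $\cL\psi=0$. In this section, constants may depend on $J$ but are uniform in $\mu\in I$.

To a closed regular component $\Ga_c$ of the level set $\{\psi=c\}$ we attach the numbers
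\[
p:=\frac1{2\pi}\int_{\Ga_c}|\nabla\psi|\,dl\,,\qquad q:=\frac{\mu c}{2\pi}\int_{\Ga_c}\frac{dl}{|\nabla\psi|}\,.
\]
If $\cL\psi=0$, the divergence theorem and the coarea formula give
\begin{equation}\label{pq}
\pd_cp=-\mu q\,.
\end{equation}

\begin{proposition}\label{P.model}
There are an interval $[T_1,T_2]$ and functions $\psi_{\mu,T}\in\cE_\mu$, involving a fixed finite set of modes with coefficients smooth in $(\mu,T)\in I\times[T_1,T_2]$, with the following property. For every large enough constant $q_0$ there are a smooth function $c_0(\mu,T)>0$ and a smooth family of noncontractible embedded closed curves $\Ga_c(\mu,T)\subset\{\psi_{\mu,T}=c\}$, defined for $c$ near $c_0(\mu,T)$, such that:
\begin{enumerate}
\item[(a)] On $\Ga_c$, the gradient of $\psi_{\mu,T}$ is nonzero and points into the upper component of $\cC\setminus\Ga_c$.
\item[(b)] At $c=c_0$ one has $q=q_0$ and $\pd_cq<0$.
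\item[(c)] At $c=c_0$, the maximum over $\mu$ of $p/(\mu c)$ for $T=T_1$ is smaller than its minimum for $T=T_2$.
\end{enumerate}
\end{proposition}

The proof takes up the rest of the section. We abbreviate $\ka:=\ka_J$, $\ka':=\ka_{2J}$ and $\ka'':=\ka_{4J}$. Since $J\geq2\mu$,
\begin{equation}\label{ratios}
2\ka<\ka'\leq\sqrt5\,\ka\,,\qquad \ka''>2\ka'\,.
\end{equation}

\subsection{Resonant cavities}

For $1\leq j\leq2J$, let $S_j$ be the strip $|X-j\pi/J|<\pi/4J$. These strips form the set where $\cos2JX>0$.

\begin{lemma}\label{L.cavity}
For each $\mu\in I$ there are domains $D_1,\dots,D_{2J}\subset\cC$ with disjoint closures, where $D_j$ is bounded above, coincides with $S_j$ in $\{Z\leq0\}$, and has a single smooth arc as its boundary. Writing $D$ for their union, there is a smooth function $g$ on $\cC$, bounded together with all its derivatives, such that:
\begin{enumerate}
\item[(a)] $D=\{g<0\}$, $|g|+|\nabla g|\geq1/C$, and $g=1$ for $Z\geq C$.
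\item[(b)] $g+\cos2JX$ and all its derivatives are $O(e^{(\ka''-\ka')Z})$.
\item[(c)] $\cL(e^{\ka'Z}g)=0$ in $D$.
\end{enumerate}
The function $g$ depends continuously on $\mu$ in $C^\infty_{\rm loc}$.
\end{lemma}

\begin{proof}
Let $D_j^0$ be the half-strip $S_j\cap\{Z<1\}$ with its corners rounded off. Push out of its tip a finger that travels in $\{Z>0\}$ and then swells until it contains a disk of radius~1. Placing the disks at different heights, the $2J$ fingers can be kept disjoint. This gives strictly increasing families $D_j^t$, $0\leq t\leq1$, which are the images of $D_j^0$ under isotopies with compact support in $\{Z>0\}$.

The Dirichlet Laplacian of $D_j^t$ has essential spectrum $[4J^2,\infty)$. The bottom of its spectrum is continuous in $t$. It equals $4J^2$ at $t=0$, and it is less than $9$ at $t=1$ by comparison with the unit disk. While it is below $4J^2$, it is a simple eigenvalue, strictly decreasing in $t$, with a positive eigenfunction. So it equals $\mu^2$ for a unique $t$, which depends continuously on $\mu$. Let $D_j$ be this domain and $\phi_j$ the eigenfunction. Separating variables in the half-strip, we can normalize $\phi_j>0$ so that
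\[
\phi_j=e^{\ka'Z}\cos2JX+O(e^{\ka''Z})\qquad\text{as }Z\to-\infty\,,
\]
with the same bound for the derivatives of the remainder.

Set $g:=-e^{-\ka'Z}\phi_j$ on $\overline{D_j}$. For very negative $Z$, extend $g$ as $-\cos2JX$ plus the remainders, continued across the walls of the strips by odd reflection and cut off in $X$. On the remaining compact part of $\pd D$, the outer normal derivative of $g$ is positive by Hopf's lemma, so any smooth extension is positive just outside $D$. A partition of unity patches these extensions with the constant~1. All the steps can be carried out continuously in $\mu$.
\end{proof}

\subsection{An approximate solution and its level sets}

We move the cavities up to a large height $T$ and add a lower mode, whose role is to create saddle points:
\[
F_T(X,Z):=e^{\ka'Z}g(X,Z-T)-\frac{\ka'}\ka e^{\ka Z}\cos JX\,.
\]
This function tends to $0$ as $Z\to-\infty$ and to $+\infty$ as $Z\to+\infty$. Hence the set
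\[
\cN_T:=\{\tfrac12\leq F_T\leq3\}
\]
is compact.

\begin{lemma}\label{L.levels}
There are $\eta,C>0$ such that the following holds for all large $T$.
\begin{enumerate}
\item[(a)] For $2\leq c\leq4$, the set $\{F_T=c\}$ is a single regular noncontractible closed curve.
\item[(b)] Let $\psi$ be smooth with $\|\psi-F_T\|_{C^2(\cN_T)}<\eta$. Then the critical points of $\psi$ in $\cN_T$ are $J$ nondegenerate saddles, and the largest critical value $c_*$ lies in $(\frac34,\frac32)$. For $c_*<c\leq2$, the set $\Ga_c:=\cN_T\cap\{\psi=c\}$ is a single noncontractible closed curve, $\nabla\psi$ points to its upper side, and $p\geq e^{\ka'T}/C$.
\end{enumerate}
\end{lemma}

\begin{proof}
The equation $F_T=c$ reads
\begin{equation}\label{upper}
g(X,Z-T)=ce^{-\ka'Z}+\frac{\ka'}\ka e^{(\ka-\ka')Z}\cos JX\,.
\end{equation}
For $0\leq c\leq5$, the right-hand side is $C^1$-small in $\{Z\geq Z_0\}$ if $Z_0$ is a large constant. Fix such a $Z_0$ and take $T$ much larger. By Lemma~\ref{L.cavity}, the part of $\{F_T=c\}$ in $\{Z\geq Z_0\}$ is a small perturbation of the translated boundary of $D$. It therefore consists of $2J$ arcs, the $j$th of which goes up along one wall of $S_j$ and returns along the other. On these arcs
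\begin{equation}\label{grad}
|\nabla F_T|\geq e^{\ka'Z}/C\,.
\end{equation}

In $\{Z\leq Z_0\}$, the function $F_T$ converges with all its derivatives, as $T\to\infty$, to
\[
F_\infty:=-e^{\ka'Z}\cos2JX-\frac{\ka'}\ka e^{\ka Z}\cos JX\,.
\]
A critical point of $F_\infty$ with $\sin JX\neq0$ would satisfy $(2-4\ka/\ka')\cos^2JX=1$, which~\eqref{ratios} excludes. So the critical points are the $J$ points with $\cos JX=-1$ and $Z=0$. There the Hessian is diagonal, with entries $J^2(4-\ka'/\ka)>0$ and $\ka'(\ka-\ka')<0$, and the critical value is $\ka'/\ka-1\in(1,\frac54)$.

This value is also the maximum of $F_\infty$ on the lines $\sin JX=0$. Hence, for $2\leq c\leq4$, the set $\{F_\infty=c\}$ avoids these lines. Between two consecutive lines it has no closed component, since there are no critical points there, and it crosses $\{Z=Z_0\}$ exactly twice, transversally. So in $\{Z\leq Z_0\}$ it consists of $2J$ arcs, each joining the right wall of a strip to the left wall of the next. The same is true of $\{F_T=c\}$ for large $T$. Together with the upper arcs we get a single closed curve, which separates the ends of $\cC$. This proves~(a).

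Outside small fixed disks around the saddles of $F_\infty$, the gradient of $F_T$ is bounded below on $\cN_T$, uniformly in $T$. For small $\eta$, this gives the description of the critical points of $\psi$, and also of every function in the segment from $F_T$ to $\psi$. The level sets of these functions with values in $[\frac34,2]$ do not meet $\pd\cN_T$. So $\Ga_2$ is isotopic to $\{F_T=2\}$ through regular level sets, and $\Ga_c$ is likewise isotopic to $\Ga_2$ for $c_*<c\leq2$. Finally, every circle $\{Z=\text{const}\}$ with $T-1\leq Z\leq T$ contains an interval of $\cN_T$ on which $F_T$ goes from $\frac12$ to $3$, so it meets $\Ga_c$. The bound for $p$ then follows from~\eqref{grad}.
\end{proof}

\subsection{Approximation by decaying modes}

\begin{lemma}\label{L.modes}
For all large $T$ there is $\psi\in\cE_\mu$ with $\|\psi-F_T\|_{C^2(\cN_T)}<\eta$.
\end{lemma}

\begin{proof}
We use the following fundamental solution of $\cL$ on $\cC$:
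\[
\cG(X,Z):=-\sum_{|k|\geq J}\frac{e^{ikX-\ka_k|Z|}}{4\pi\ka_k}+\mathbf 1_{\{Z>0\}}\sum_{|k|<J}e^{ikX}\,\frac{\sinh\ka_kZ}{2\pi\ka_k}\,.
\]
In the second sum $\ka_k$ may be imaginary, or zero, in which case one takes the limit. The function $\cG$ is locally integrable, and away from its pole it is analytic and $O(e^{\ka Z})$.

We first correct $F_T$ to an exact solution. By Lemma~\ref{L.cavity}, $\cL(e^{\ka'Z}g)=e^{\ka''Z}g_1$, where $g_1$ is bounded with all its derivatives and vanishes on $D$. Hence
\[
\cL F_T=e^{-(\ka''-\ka')T}e^{\ka''Z}g_1(X,Z-T)\,.
\]
Let $E:=\chi(F_T)\,\cL F_T$, where $\chi$ is smooth, equal to $1$ on $(-\infty,4]$ and to $0$ on $[5,\infty)$. By~\eqref{upper} and Lemma~\ref{L.cavity}(a), a point with $F_T\leq5$ and $Z\geq Z_0$ lies within distance $Ce^{(\ka-\ka')Z}$ of the translate of $D$. In particular $Z\leq T+C$. Since $g_1$ vanishes to infinite order on $\pd D$, at such a point every derivative of $g_1(X,Z-T)$ is $O(e^{-lZ})$ for every $l$. The derivatives of $\chi(F_T)$ grow at most exponentially in $Z$, uniformly in $T$. It follows that, on the whole cylinder,
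\[
|D^jE|\leq C_je^{-(\ka''-\ka')T}e^{-\ka''|Z|}\,,\qquad |D^j(\cG*E)|\leq C_je^{-(\ka''-\ka')T}e^{\ka Z}\,.
\]
Thus $\tilde\psi:=F_T-\cG*E$ solves $\cL\tilde\psi=0$ in $\{F_T<4\}$ and is $O(e^{\ka Z})$ as $Z\to-\infty$. Moreover,
\[
\|\tilde\psi-F_T\|_{C^2(\cN_T)}\leq Ce^{-(\ka''-\ka'-\ka)T}\,,
\]
which is less than $\eta/2$ for large $T$ by~\eqref{ratios}.

Now fix $T$. We approximate $\tilde\psi$ by sweeping poles, as in~\cite[Lemma~8.1]{EP15}. By interior estimates, it is enough to approximate it uniformly on $\cN':=\{\frac14\leq F_T\leq\frac{13}4\}$. Let $\chi_1$ be smooth, equal to $1$ on $(-\infty,\frac72]$ and to $0$ on $[\frac{15}4,\infty)$. Then $f:=\cL(\chi_1(F_T)\tilde\psi)$ has compact support in $O:=\{F_T>\frac{13}4\}$, and $O$ is connected by Lemma~\ref{L.levels}(a). The function $\chi_1(F_T)\tilde\psi-\cG*f$ is annihilated by $\cL$ and is $O(e^{\ka Z})$ on all of $\cC$. It can therefore contain only the modes $e^{\pm iJX+\ka Z}$, so it belongs to $\cE_\mu$.

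Let $\si$ be a measure on $\cN'$ that annihilates $\cE_\mu$. The function $x'\mapsto\int\cG(x-x')\,d\si(x)$ is analytic in $O$. By the series for $\cG$, it vanishes when $x'$ is higher than all points of $\cN'$. So it vanishes in $O$, and $\si$ annihilates $\cG*f$, hence $\tilde\psi$. The Hahn--Banach theorem concludes the proof.
\end{proof}

\subsection{Choice of the level}

\begin{proof}[Proof of Proposition~\ref{P.model}]
Fix $T_1$ so that the last two lemmas hold for $T\geq T_1$. If $\psi$ is as in Lemma~\ref{L.modes} and $c_*<c\leq2$, then~\eqref{pq} and the coarea formula give
\[
p(c)\leq p(2)+C|\cN_T|\,,\qquad p(2)\leq2\int_{3/2}^2p\,dc\leq\int_{\cN_T}|\nabla\psi|^2\,.
\]
So, for $T=T_1$, the quotient $p/(\mu c)$ has an upper bound that does not depend on $\mu$, $\psi$ or $c$. By the lower bound in Lemma~\ref{L.levels}(b), we can fix $T_2$ so that~(c) holds for any such choices.

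A set of coefficients that satisfies the inequality of Lemma~\ref{L.modes} at one value of $(\mu,T)$ also satisfies it at nearby values, and the inequality is convex in the coefficients. A partition of unity on $I\times[T_1,T_2]$ therefore yields a smooth family $\psi_{\mu,T}$ satisfying it. Lemma~\ref{L.levels}(b) provides a continuous function $c_*(\mu,T)$ and curves $\Ga_c$ with property~(a).

We claim that, uniformly in $(\mu,T)$, one has $q\to\infty$ and $\pd_cq\to-\infty$ as $c\downarrow c_*$. By compactness we may work near one value of the parameters. Around each saddle whose critical value is $c_*$ at that value, take Morse coordinates, depending smoothly on the parameters, in which $\psi=c_i+\xi_1\xi_2$ on a box $|\xi_1|,|\xi_2|\leq d$. The contribution to $\int_{\Ga_c}dl/|\nabla\psi|$ from outside these boxes is bounded, and so is its derivative in $c$. With $t:=c-c_i>0$, the contribution of a box is a sum of four integrals of the form
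\[
\int_{\sqrt t}^d\omega(\xi,t/\xi)\,\frac{d\xi}\xi\,,
\]
with $\omega$ smooth and positive. Each of them is comparable to $|\log t|$ and has derivative $-\omega(0,0)/2t+O(t^{-1/2})$. The smallest of the numbers $t$ is $c-c_*$, so the claim follows.

Choose $d_0>0$ so that $\pd_cq<0$ for $c_*<c\leq c_*+d_0$. If $q_0$ exceeds all the values of $q$ at $c=c_*+d_0$, the equation $q=q_0$ has a unique solution $c_0(\mu,T)$ in this interval. It is smooth by the implicit function theorem, which proves~(b).
\end{proof}

\section{Invariant tori of rapidly oscillating forms}\label{S.KAM}

If $u$ is a Beltrami field and $u^\flat$ is its dual 1-form, then $u$ spans the kernel of $du^\flat$ wherever $du^\flat\neq0$. We will therefore phrase the dynamics in terms of 1-forms.

\subsection{Twist tori}

Let $\Si$ be the quotient of the plane, with coordinates $y=(s,\te)$, by the lattice spanned by $(\ell,0)$ and $(\tau,2\pi)$, where $\ell>0$. Then $\te$ and $\vartheta:=(2\pi s-\tau\te)/\ell$ are angular coordinates on $\Si$. Let $M:=\Si\times(-\de,\de)$, with last coordinate $r$, and let $\be$ be a smooth 1-form on $M$ such that $d\te\wedge d\be$ does not vanish.

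Subtracting an exact form, we can remove the $dr$ component of $\be$ and write it as $P\,d\vartheta-H\,d\te$, with $\pd_rP\neq0$. In the coordinates $(\vartheta,\te,P)$, the integral curves of $\ker d\be$ solve Hamilton's equations
\[
\frac{d\vartheta}{d\te}=\pd_PH\,,\qquad \frac{dP}{d\te}=-\pd_\vartheta H\,.
\]
We call a smooth graph $\{r=f(y)\}$ a \emph{twist torus} of $\be$ if it is invariant, its rotation number is Diophantine, and $\pd_P^2H$ does not vanish on it.

We use two classical results. The first is the Herman--Yoccoz theorem~\cite{Yo}: a smooth circle diffeomorphism with Diophantine rotation number is smoothly conjugate to a rotation. In particular, twist tori are quasiperiodic. The second is the smooth KAM theorem, in the following form.

\begin{theorem}\label{T.KAM}
Let $\{r=f_0\}$ be a twist torus of $\be_0$.
\begin{enumerate}
\item[(a)] Given $m$ and $\eta>0$, there are $k$ and $\eta'>0$ such that every smooth form $\be$ with $\|\be-\be_0\|_{C^k(M)}<\eta'$ has a twist torus $\{r=f\}$ with $\|f-f_0\|_{C^m}<\eta$.
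\item[(b)] Every one-sided neighborhood of the torus contains a family of pairwise disjoint twist tori, with distinct rotation numbers, whose union has positive measure.
\end{enumerate}
\end{theorem}

Part~(a) is the persistence theorem for a nondegenerate Diophantine torus~\cite{SZ,GL}, applied to $H$. Part~(b) follows from the Birkhoff normal form at the torus and~\cite{Po}; see also~\cite{FK} and~\cite[Section~5]{CEP}.

\subsection{Averaging}

Let $N$ be a large integer and $\ep:=1/N$. A function, form or vector field on $M$ is \emph{two-scale} if its coefficients have the form $a(y,r,N\te)$, where $a(y,r,\vp)$ stays bounded in $C^\infty(M\times\SS^1)$ as $N\to\infty$. We write $\cS$ for any such object, and $\equiv$ for equality modulo exact forms. If $a$ is a two-scale function and $\bar a$ is its mean in $\vp$, then
\begin{equation}\label{mean}
a\,d\te\equiv\bar a\,d\te+\ep\cS\,.
\end{equation}
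To see this, differentiate $\ep A(y,r,N\te)$, where $\pd_\vp A=a-\bar a$. The next lemma is one-frequency averaging, written with Moser's path method.

\begin{lemma}\label{L.average}
Let $\be_0$ be a fixed form with $d\te\wedge d\be_0\neq0$ on $\overline M$, and let $\be\equiv\be_0+\ep\cS$. For every $j\geq1$, after shrinking $M$ slightly, there is for large $N$ an embedding $\Xi=\id+\ep\cS$ that preserves $\te$ and satisfies
\[
\Xi^*\be\equiv\be_0+\ep\bar a\,d\te+\ep^j\cS\,,
\]
where $\bar a$ is bounded in $C^\infty(M)$. In particular, up to an exact form, $\Xi^*\be=\be_0+O(\ep)$ in $C^{j-1}(M)$.
\end{lemma}

\begin{proof}
For $j=1$ take the identity. Suppose that, after a change of variables of this kind, $\be\equiv\be_0+\ep\bar a\,d\te+\ep^j\be_1$ with $\be_1$ two-scale. Since $d\be_0$ is nondegenerate on $\ker d\te$, there is a two-scale vector field $Y$ with $d\te(Y)=0$ such that $i_Yd\be_0+\be_1$ is a multiple of $d\te$. As $d\be=d\be_0+d\te\wedge\cS+\ep\cS$, we have
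\[
i_Yd\be=-\be_1+\cS\,d\te+\ep\cS\,.
\]
Let $\Xi_t$ be the flow of $\ep^jY$. The phase $N\te$ is constant along it, so $\Xi_t=\id+\ep^j\cS$. Hence pulling back by $\Xi_t$ changes a two-scale 1-form only by terms $\cS\,d\te+\ep\cS$. By Cartan's formula,
\[
\Xi_1^*\be\equiv\be+\ep^j\int_0^1\Xi_t^*(i_Yd\be)\,dt\equiv\be_0+\ep\bar a\,d\te+\ep^j\cS\,d\te+\ep^{j+1}\cS\,.
\]
Applying~\eqref{mean} to the third term completes the induction.
\end{proof}

\section{Beltrami fields concentrated near a torus}\label{S.local}

In this section $\Si\subset\RR^3$ is an analytic torus, $\Om$ is the bounded component of its complement, and $\la>0$. By the Helmholtz equation we mean $\De w+\la^2w=0$. We write
\[
G(x):=\frac{\cos\la|x|}{4\pi|x|}\,,\qquad \cB w:=\frac{\curl\curl w+\la\curl w}{\la^2}\,.
\]
As in~\cite[Section~8]{EP15}, we use that $(\De+\la^2)G=-\de_0$, that $\cB$ maps vector solutions of the Helmholtz equation to solutions of~\eqref{Beltrami}, and that $\cB v=2v$ if $v$ solves~\eqref{Beltrami}.

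\begin{theorem}\label{T.local}
Fix a compact set $S\subset\Om$, an integer $m\geq1$ and $b>0$. There are a neighborhood $U$ of $\overline\Om$ and a constant $C$ such that, for all large $\la$, there is a solution $v$ of~\eqref{Beltrami} in $U$ with the following properties:
\begin{enumerate}
\item[(a)] $|v|\leq e^{C\la}$ in $U$.
\item[(b)] $\|v\|_{C^m(S)}\leq e^{-b\la}$.
\item[(c)] Let $u$ solve~\eqref{Beltrami} in $\Om$ with $|u-v|\leq e^{-\la/2}$. Then $u$ has an invariant torus $\Phi(\Si)\subset\Om$ which, in suitable coordinates, is a twist torus of $u^\flat$. The diffeomorphism $\Phi$ obeys~\eqref{rate} and is the identity at distance greater than $C/\la$ from $\Si$.
\end{enumerate}
\end{theorem}

\subsection{Coordinates and parameters}

By the uniformization theorem, $\Si$ has analytic coordinates $y=(s,\te)$ as in Section~\ref{S.KAM} in which its metric is $\rho^{-2}(ds^2+d\te^2)$, with $\rho(y)>0$. Let $e_s,e_\te$ be the unit coordinate vectors and $\mathbf n$ the outer normal. We choose the sign of $s$ so that $(e_s,e_\te,\mathbf n)$ is positively oriented. Near $\Si$ we use the coordinates $(y,z)$, where $z$ is the signed distance, negative in $\Om$. Set
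\[
\nu:=3\max\rho\,,\quad \mu(y):=\frac\nu{\rho(y)}\,,\quad N:=\Big\lfloor\frac\la\nu\Big\rfloor\,,\quad \ep:=\frac1N\,,\quad X:=N\te\,,\quad Z:=N\rho(y)z\,.
\]
Then $\mu$ takes values in $I=[3,\mu_1]$, with $\mu_1:=\nu/\min\rho$, and $\ep\la=\nu+\ep\la'$ with $0\leq\la'<\nu$. All the estimates below are uniform in $\la'$.

Choose $r_0>0$ so that the embedding $\iota$ of $\Si$, the function $\rho$, the frame, and the coefficients of the Laplacian in the coordinates $(y,z)$ (for small $z$) are holomorphic near the strip $V:=\{|\operatorname{Im}y|\leq r_0\}$. Decreasing $r_0$, we can assume that $\operatorname{Re}\rho^2\geq\frac12(\min_\Si\rho)^2$ in $V$, and that $(x-\iota(y))\cdot(x-\iota(y))$ has positive real part for $x\in S$ and $y\in V$. Then $G(x-\iota(y))$ is holomorphic in $y$, and there is $C_0$ such that
\begin{equation}\label{Gbound}
|(D^jG)(x-\iota(y))|\leq C_je^{C_0\la}\,,\qquad x\in S,\; y\in V\,.
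\end{equation}
The constants $\nu,r_0,C_0$ depend only on $\Si$ and $S$. We now fix an integer
\begin{equation}\label{J}
J\geq\max\{2\mu_1,\;2\nu(C_0+b+1)/r_0\}\,.
\end{equation}

\subsection{The profile}

A \emph{profile} is a real-valued finite sum
\[
\Psi(y,X,Z)=\sum_{|k|\geq J}a_k(y)\,e^{ikX+\ka_k(\mu(y))Z}\,,\qquad a_k\in C^\infty(\Si)\,.
\]

\begin{definition}\label{D.adm}
A profile is \emph{admissible} if there are $\de\in(0,\frac12)$, a smooth function $c_1(y)$, and a smooth family of diffeomorphisms of $\cC$,
\[
h_y(\vp,r)=\big(\vp+\xi(y,\vp,r),\,\zeta(y,\vp,r)\big)\,,
\]
with $\xi$ real-valued and $(\xi,\zeta)=(0,r)$ for large $|r|$, such that:
\begin{enumerate}
\item[(a)] For $|r|\leq\de$, one has $\zeta\leq-1$ and $\Psi(y,h_y(\vp,r))=c_1(y)+r$.
\item[(b)] The form $\be_0:=\mu\,(c_1+r)\,ds+p_1\,d\te$ has a twist torus in $M=\Si\times(-\de,\de)$, where
\[
p_1(y,r):=\frac1{2\pi}\int_0^{2\pi}\big[(1+\xi_\vp)\,\Psi_Z\circ h_y-\zeta_\vp\,\Psi_X\circ h_y\big]\,d\vp\,.
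\]
\end{enumerate}
\end{definition}

Notice that $p_1$ is the number $p$ of Section~\ref{S.model} for the corresponding level curve of $\Psi(y,\cdot)$, and that $d\te\wedge d\be_0$ never vanishes.

\begin{lemma}\label{L.profile}
There is an admissible profile whose coefficients $a_k$ are trigonometric polynomials.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{P.model}, choosing $q_0$ so that $(2\pi q_0-\tau)/\ell$ is Diophantine. After a translation in $Z$, which preserves $\cE_\mu$, all the curves $\Ga_c$ lie in $\{Z\leq-2\}$. For each $T$, consider the foliation of $\Si$ defined by
\[
\mu c_0\,ds+p\,d\te=0\,,
\]
where $\mu=\mu(y)$, $c_0=c_0(\mu(y),T)$, and $p$ is evaluated at $c_0$. Its leaves solve $ds/d\te=-p/(\mu c_0)$. Its rotation number is a continuous real function of $T$, and takes different values at $T_1$ and $T_2$ by Proposition~\ref{P.model}(c). Fix $T$ so that it is Diophantine. By the Herman--Yoccoz theorem the foliation is diffeomorphic to a linear one, so there is a smooth function $A(y)>0$ such that
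\begin{equation}\label{closed}
A\,(\mu c_0\,ds+p\,d\te)\quad\text{is closed.}
\end{equation}

Set $\Psi:=A\,\psi_{\mu(y),T}$ and $c_1:=Ac_0$, and label the curves $\Ga_c$ by $r:=A(c-c_0)$. The curves near $\Ga_{c_0}$ foliate a noncontractible annulus, which depends on $y$ only through the point $\mu(y)$ of the interval $I$. By the isotopy extension theorem, there is a family of compactly supported diffeomorphisms of $\cC$, smooth in $\mu$ and compactly isotopic to the identity, that map the circle at height $c-c_0$ onto $\Ga_c$. Composing with a compactly supported change of the vertical variable that equals $r\mapsto r/A(y)$ near $0$, we obtain $h_y$ satisfying Definition~\ref{D.adm}(a).

In the variables $(y,c)$ we have $\be_0=A(\mu c\,ds+p\,d\te)$. By~\eqref{closed}, $d\be_0$ restricts to zero on the torus $\{c=c_0\}$, so this torus is invariant. In the notation of Section~\ref{S.KAM},
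\[
P=\frac{A\mu\ell c}{2\pi}\,,\qquad H=-A\Big(p+\frac{\mu\tau c}{2\pi}\Big)\,,\qquad \pd_PH=\frac{2\pi q-\tau}\ell\,,
\]
where we have used~\eqref{pq}. By Proposition~\ref{P.model}(b) and the choice of $q_0$, it is a twist torus. So $\Psi$ is admissible.

Finally, replace the $a_k$ by trigonometric polynomials that are close to them in $C^\infty$. By the implicit function theorem, property~(a) is restored, with a smaller $\de$, by a $C^\infty$-small compactly supported change of the variable $r$ in $h_y$, depending on $(y,\vp)$. The form $\be_0$ changes little in $C^\infty$, so property~(b) persists by Theorem~\ref{T.KAM}(a).
\end{proof}

We fix this profile, which does not depend on $\la$.

\subsection{Construction of the local field}

We will need the Cauchy--Kowalewski theorem with a bound in terms of the frequency.

\begin{lemma}\label{L.CK}
Let $\Si'$ be an analytic surface in $\RR^3$. Fix a compact subset of $\Si'$ and a complex neighborhood of $\Si'$. There are a neighborhood $U\subset\RR^3$ of the compact set and a constant $C$ such that the following holds for $\la\geq1$. For any Cauchy data that are holomorphic and bounded by $1$ in the complex neighborhood, the Helmholtz equation has a solution in $U$ with these data, bounded by $e^{C\la}$.
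\end{lemma}

\begin{proof}
Multiply the data by $e^{\la t}$ and solve the Cauchy problem for the Laplace equation in the variables $(x,t)\in\RR^4$, near $\Si'\times\{|t|<1\}$. In the linear Cauchy--Kowalewski theorem, the domain of existence depends only on the operator and on the complex domain of the data, and the solution is bounded by a multiple of their supremum. By uniqueness, the solution is annihilated by $\pd_t-\la$. Its value at $t=0$ is the required function.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.local}, parts (a) and (b)]
Put $t:=Nz$ and $\si_k:=(k^2\rho^2-\nu^2)^{1/2}$, so that $\si_kt=\ka_kZ$. For $|k|\geq J$, the function $\si_k$ is holomorphic and nonzero near $V$, because $\operatorname{Re}(k^2\rho^2)\geq2\nu^2$ in $V$. Taylor expansion in $z=\ep t$ gives
\[
\ep^2e^{-ikN\te}(\De+\la^2)e^{ikN\te}\sim\pd_t^2-\si_k^2+\sum_{j\geq1}\ep^jL_{k,j}\,.
\]
Here the $L_{k,j}$ are differential operators in $(y,t)$ whose coefficients are polynomials in $t$ and $\la'$, holomorphic in $y$ near $V$.

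Consider the products of $e^{\si_kt}$ with polynomials in $t$ whose coefficients are holomorphic near $V$. This class is preserved by the $L_{k,j}$, and $\pd_t^2-\si_k^2$ maps it onto itself. Starting from $f_{k,0}:=a_ke^{\si_kt}e_s$, we can therefore solve recursively in this class, one Cartesian component at a time,
\[
(\pd_t^2-\si_k^2)f_{k,j}=-\sum_{i=1}^jL_{k,i}f_{k,j-i}\,,\qquad f_{-k,j}=\overline{f_{k,j}}\ \text{ for real }y\,.
\]
Let $l$ be a large integer, to be fixed in the proof of~(c). With a cutoff function $\chi$ of small fixed support, equal to $1$ near $0$, set
\[
W:=\chi(z)\sum_k\sum_{j=0}^l\ep^je^{ikN\te}f_{k,j}(y,Nz)\,.
\]
Then $\|(\De+\la^2)W\|_{C^j(\overline\Om)}\leq C_j\ep^{l-1-j}$. For $x\in\Om$, define
\begin{equation}\label{layer}
w(x):=\int_\Si\big[G(x-\cdot)\,\pd_{\mathbf n}W-W\,\pd_{\mathbf n}G(x-\cdot)\big]\,dS\,,\qquad v:=\cB w\,.
\end{equation}
The field $w$ solves the Helmholtz equation, so $v$ solves~\eqref{Beltrami}. By Green's formula, $w-W=G*[\mathbf 1_\Om(\De+\la^2)W]=O(\ep^{l-1})$ in $\Om$. Interior estimates on balls of radius comparable to $\ep$ then give
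\begin{equation}\label{wW}
|D^j(w-W)|\leq C_j\ep^{l-1-j}\qquad\text{where }Z\leq-\tfrac12\,.
\end{equation}

The Cauchy data of $W$ on $\Si$ are holomorphic and bounded by $e^{C\la}$ in $V$. By Lemma~\ref{L.CK}, they are the data of a solution $W_1$ of the Helmholtz equation, bounded by $e^{C\la}$ in a fixed neighborhood of $\Si$. We may replace $W$ by $W_1$ in~\eqref{layer}, and then use Green's formula to move the surface of integration to $\{z=d\}$, for a small fixed $d>0$. This extends $w$ to a fixed neighborhood of $\overline\Om$ and proves~(a).

For $x\in S$, formula~\eqref{layer} expresses each derivative of $w$ as a finite sum of integrals $\int e^{ikN\te}R_k(x,y)\,ds\,d\te$ with $|k|\geq J$. By~\eqref{Gbound}, $R_k$ is holomorphic in $y$ and bounded by $C\la e^{C_0\la}$ in $V$. Shifting $\te$ to $\te+ir_0\operatorname{sign}k$, we get
\[
\|v\|_{C^m(S)}\leq C\la\,e^{C_0\la-JNr_0}\,.
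\]
Since $N\geq\la/2\nu$, part~(b) follows from~\eqref{J} for large $\la$.
\end{proof}

\subsection{The invariant torus}

\begin{proof}[Proof of Theorem~\ref{T.local}, part (c)]
Using the coordinates $(s,\te,Z)$ in both source and target, define
\[
\Theta(s,\te,r):=\big(s,\;\te+\ep\xi(y,N\te,r),\;\zeta(y,N\te,r)\big)\,.
\]
This map is the identity for large $|r|$, so it extends by the identity to $\RR^3$. In the variables $(Ns,N\te,r)$, its differential is $\operatorname{diag}(1,Dh_y)+O(\ep)$. Thus $\Theta$ is a proper local diffeomorphism of $\RR^3$, hence a diffeomorphism. In Euclidean terms, its displacement is $\ep$ times a function of $(y,N\te,Nz)$ with bounded derivatives. So $\Theta$ obeys~\eqref{rate} and is the identity at distance greater than $C/\la$ from $\Si$.

Let us compute the field in a layer $-C\leq Z\leq0$. In the next two formulas, $O(\ep)$ stands for $\ep$ times a field or form whose Cartesian components are functions of $(y,X,Z)$, bounded in $C^\infty$. We have $W=\Psi e_s+O(\ep)$. Since $e_s$ is orthogonal to the two directions of rapid variation, $\la^{-1}\Div W=O(\ep)$. Using $\curl\curl=\nabla\Div-\De$ and $N\rho/\la=1/\mu+O(\ep)$, we find
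\[
\cB W=\Psi e_s+\frac{\Psi_Ze_\te-\Psi_X\mathbf n}\mu+O(\ep)\,,
\]
that is,
\[
\nu\,(\cB W)^\flat=\mu\Psi\,ds+\Psi_Z\,d\te-\ep\Psi_X\,dZ+O(\ep)\,.
\]
On $M$ we have $\Theta^*d\te=(1+\xi_\vp)\,d\te+\ep\cS$ and $\Theta^*(\ep\,dZ)=\zeta_\vp\,d\te+\ep\cS$. The variables $(X,Z)$ pull back to $h_y(N\te,r)$, and $y$ pulls back to $y+\ep\cS$. Definition~\ref{D.adm} and~\eqref{mean} therefore yield
\[
\nu\,\Theta^*(\cB W)^\flat\equiv\be_0+\ep\cS\,.
\]

Let $k$ be the integer given by Theorem~\ref{T.KAM}(a) for $\be_0$ and $m$. Apply Lemma~\ref{L.average} with $j=k+1$ to get an embedding $\Xi$. The derivatives of $\Theta\circ\Xi$ up to order $k+1$ are bounded by a power of $\la$ whose exponent depends only on $k$. So, by~\eqref{wW}, we can fix $l$ in terms of $k$ so that the pullback of $(v-\cB W)^\flat$ is $O(\ep)$ in $C^k(M)$. The same is true of $(u-v)^\flat$. Indeed, $u-v$ solves the Helmholtz equation in $\Om$, so its derivatives of order $j$ are $O(\la^je^{-\la/2})$ where $Z\leq-1$. Altogether,
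\[
\nu\,(\Theta\circ\Xi)^*u^\flat\equiv\be_0+O(\ep)\qquad\text{in }C^k(M)\,.
\]
For large $\la$, Theorem~\ref{T.KAM}(a) gives a twist torus $\{r=f(y)\}$ of this form, with $f$ bounded in $C^m$. Its image under $\Theta\circ\Xi$ is an invariant torus of $u$.

It remains to define $\Phi$. The projection of $\Xi(y,f(y))$ to $\Si$ preserves each circle $\{\te=\text{const}\}$ and is $C^1$-close to the identity on it, so it is a diffeomorphism of $\Si$. In the variables $Ny$, it has bounded derivatives up to order $m$ and Jacobian determinant $1+O(\ep)$. Hence $\Xi(\{r=f\})$ is a graph $\{r=\tilde f(y)\}$, with $|\tilde f|<\frac12$ and $|D^j\tilde f|\leq C\la^j$ for $j\leq m$. Take a compactly supported function $\chi_0$ with $\chi_0(0)=1$ and $|\chi_0'|\leq1$, and set
\[
\Phi(y,Z):=\Theta\big(y,\,Z+\chi_0(Z)\tilde f(y)\big)\,.
\]
A unit of $Z$ corresponds to a Euclidean length of order $1/\la$, so $\Phi$ has all the stated properties.
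\end{proof}

\section{Approximation with exponential bounds}\label{S.approx}

We need to know the cost of Runge approximation at high frequency. The proof below uses the duality between approximation and propagation of smallness, as in~\cite{RS}. Frequency-dependent bounds of this kind for the Helmholtz equation were obtained in~\cite{GRZ}.

\begin{lemma}\label{L.Runge}
Let $K$ be a compact set with connected complement, contained in an open ball $B$. Fix a neighborhood $U$ of $K$, an integer $m$ and $b>0$. There is $C$ such that, if $\la\geq1$ and $v$ solves~\eqref{Beltrami} in $U$ with $|v|\leq e^{b\la}$, then there is a solution $u$ of~\eqref{Beltrami} in $B$ with
\[
\|u-v\|_{C^m(K)}\leq e^{-b\la}\,,\qquad \sup_B|u|\leq e^{C\la}\,.
\]
\end{lemma}

\begin{proof}
Take a compact neighborhood $K'\subset U\cap B$ of $K$ with connected complement, and a ball $B'$ whose closure is disjoint from $\overline B$. We treat one Cartesian component of $v$ at a time, and keep the name $v$ for it. Cutting $v$ off outside a neighborhood of $K'$, we can write $v=G*f$ on $K'$, where $f$ is supported in a fixed compact set $S\subset\RR^3\setminus K'$ and $|f|\leq e^{C\la}$.

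For $g\in L^2(K')$, let $H:=G*g$. Then $|H|\leq C\|g\|_{L^2}$ everywhere, and $e^{\la t}H(x)$ is harmonic in the connected open set $(\RR^3\setminus K')\times(-1,1)$. The three-balls inequality for harmonic functions, iterated along chains of balls (see e.g.~\cite{ARRV}), gives $a\in(0,1)$, independent of $\la$, such that
\[
\sup_S|H|\leq e^{C\la}\|H\|_{L^2(B')}^a\|g\|_{L^2}^{1-a}\,.
\]
Let $b_1>b$. Since $\int_{K'}vg=\int fH$, Young's inequality yields
\[
\Big|\int_{K'}vg\Big|\leq e^{-b_1\la}\|g\|_{L^2}+e^{C_1\la}\|G*g\|_{L^2(B')}\,,
\]
with $C_1$ depending on $b_1$. The right-hand side is the support function of the closed convex set
\[
\big\{v_1+G*f_1:\ \|v_1\|_{L^2(K')}\leq e^{-b_1\la},\ \|f_1\|_{L^2(B')}\leq e^{C_1\la}\big\}\subset L^2(K')\,.
\]
By the Hahn--Banach theorem, $v$ belongs to this set.

Collecting the three functions $G*f_1$, we get a vector solution $w$ of the Helmholtz equation in $B$ with $\|w\|_{C^2(B)}\leq e^{C\la}$ and $\|w-v\|_{L^2(K')}\leq3e^{-b_1\la}$. Set $u:=\frac12\cB w$, so that $u-v=\frac12\cB(w-v)$. Interior estimates cost only a power of $\la$, so the lemma follows by taking $b_1$ large.
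\end{proof}

Decay at infinity will come from the following result of Enciso and Peralta-Salas.

\begin{theorem}[{\cite[Theorem~8.3]{EP15}}]\label{T.EP}
A solution of~\eqref{Beltrami} in a neighborhood of a compact set with connected complement can be approximated on that set, in any $C^k$ norm, by solutions $u$ in $\RR^3$ with $|D^ju(x)|<C_j/|x|$ for all $j$.
\end{theorem}

\section{Proof of the main theorem}\label{S.main}

\begin{proof}[Proof of Theorem~\ref{T.relative}]
We may assume $m\geq1$. Let $\Om_j$ be the bounded domain enclosed by $\Si_j$. Order the tori so that $\Om_i\subset\Om_j$ implies $i\leq j$, and set
\[
K_0:=K\,,\qquad K_j:=K_{j-1}\cup\overline{\Om_j}\,.
\]
Then $K_{j-1}$ does not meet $\Si_j$. Each $K_j$ is a disjoint union of some of the sets $\overline{\Om_i}$ and of an open and closed subset of $K$, so its complement is connected by Alexander duality. Fix an open ball $B\supset K_n$, and let $\eta:=e^{-(b+1)\la}$.

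We construct solutions $u_0,\dots,u_n$ of~\eqref{Beltrami} in $B$, each bounded by $e^{C\la}$ for some $C$ independent of $\la$. Lemma~\ref{L.Runge} gives $u_0$ with $\|u_0-v\|_{C^m(K)}\leq\eta$. Suppose that $u_0,\dots,u_{j-1}$ have been constructed for all large $\la$, and take $b_j\geq1$, independent of $\la$, such that
\begin{equation}\label{old}
|u_0+\dots+u_{j-1}|\leq e^{(b_j-1)\la}\qquad\text{in }B\,.
\end{equation}
Apply Theorem~\ref{T.local} to $\Si_j$, with $S=K_{j-1}\cap\Om_j$ and exponent $b_j+b+1$, and call $v_j$ the resulting field. Consider the field that equals $e^{b_j\la}v_j$ near $\overline{\Om_j}$ and zero near $K_j\setminus\overline{\Om_j}$. It is bounded by $e^{C\la}$ in a fixed neighborhood of $K_j$. By Lemma~\ref{L.Runge}, there is a solution $u_j$ in $B$, bounded by $e^{C\la}$, that approximates it within $\eta$ in $C^m(K_j)$. By Theorem~\ref{T.local}(b),
\begin{equation}\label{new}
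\|u_j\|_{C^m(K_{j-1})}\leq2\eta\,.
\end{equation}

By Theorem~\ref{T.EP}, there is a global solution $u$ with the stated decay that is within $\eta$ of $u_0+\dots+u_n$ in $C^m(K_n)$. From~\eqref{old} and~\eqref{new} we get, for large $\la$,
\begin{gather*}
\|u-v\|_{C^m(K)}\leq(2n+2)\eta\leq e^{-b\la}\,,\\
\sup_{\Om_j}|e^{-b_j\la}u-v_j|\leq e^{-\la}+(2n+2)\eta\leq e^{-\la/2}\,.
\end{gather*}
Multiplying a field by a constant does not change its invariant tori. So Theorem~\ref{T.local}(c) gives an invariant torus of $u$ near each $\Si_j$. The corresponding diffeomorphisms have disjoint supports, and we let $\Phi$ be their composition.

Each $\Phi(\Si_j)$ is a twist torus, so it is quasiperiodic, and~(i) follows from Theorem~\ref{T.KAM}(b). The return map to $\{\te=0\}$ preserves area. Between two of the tori in~(i) it acts on an annulus whose boundary circles have different rotation numbers, so the Poincar\'e--Birkhoff theorem gives~(ii).

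Finally, let $u'$ be divergence-free and close to $u$ on a ball containing the torus. By the Poincar\'e lemma, $\la u'$ is the curl of a field close to $u$. Theorem~\ref{T.KAM}(a), applied to the dual 1-form of that field, gives structural stability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.main}]
Replacing $u(x)$ by $u(-x)$ changes the sign of $\la$ and reflects the configuration, so we can take $\la>0$. After a compactly supported diffeomorphism that is as small as we wish in $C^1$, the tori and the link are analytic. The estimate~\eqref{rate} with $m\geq1$ implies $\|\Phi-\id\|_{C^{0,\al}}\leq C\la^{\al-1}$. So it is enough to treat the analytic case.

We will apply Theorem~\ref{T.relative} with $K$ the disjoint union of thin closed tubular neighborhoods of the components of $L$ and of one small closed ball in each component of $\RR^3\setminus\bigcup_i\Si_i$. Let us define $v$ near these sets.

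By~\cite{EPR}, there is a solution of $\curl v_*=v_*$ in $\RR^3$ with a horseshoe. Horseshoes persist under $C^1$-small perturbations, so by Theorem~\ref{T.EP} we may take $v_*$ bounded. Near the ball with center $x_0$ we set $v(x):=v_*(\la(x-x_0))$.

Near a component $\ga$ of $L$ we use the construction of~\cite{EP12}, keeping track of $\la$. Take an analytic annulus $\Si'$ with core $\ga$, with geodesic normal coordinates $(a,t)$, where $a$ is the arc length on $\ga=\{t=0\}$. Let $Y$ be the tangent field dual to the closed form $da-t\,dt$. By~\cite[Theorem~3.1]{EP12}, an analytic field tangent to an oriented analytic surface extends to a local solution $v$ of~\eqref{Beltrami} whenever its dual form is closed on the surface. The curve $\ga$ is a periodic orbit of $v$. Its multiplier along $\Si'$ is $e^{-|\ga|}$, where $|\ga|$ is its length, and the other one is $e^{|\ga|}$ because $\Div v=0$.

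The equations $\curl v=\la v$ and $\Div v=0$ express the normal derivative of $v$ on $\Si'$ as an affine function of $\la$ with fixed analytic coefficients. Hence $|v|=1$ and $|Dv|\leq C\la$ on $\ga$. Moreover, by Lemma~\ref{L.CK} and analytic continuation, $v$ solves~\eqref{Beltrami} in a fixed neighborhood of $\ga$, where $\|v\|_{C^{m+3}}\leq e^{C\la}$. We take the tubular neighborhoods in $K$ inside these sets.

Apply Theorem~\ref{T.relative} to $e^{-C\la}v$ and multiply the result by $e^{C\la}$. For any fixed $b$ we obtain a global field $u$ that has the desired tori, satisfies~(i) and~(ii), and obeys $\|u-v\|_{C^{m+2}(K)}\leq e^{-b\la}$. After rescaling, the persistence of horseshoes gives~(iv).

It remains to check~(iii). In what follows $C$ may grow from line to line, but does not depend on $b$. We have $|Dv|\leq C\la$ within distance $e^{-C\la}$ of $\ga$. By Gronwall's inequality, the return map $\Pi$ of $v$ is defined on a normal disk of radius $e^{-C\la}$, and $\|\Pi\|_{C^2}\leq e^{C\la}$. At the fixed point, $\det(D\Pi-\id)=2-2\cosh|\ga|$ is a nonzero constant, so $|(D\Pi-\id)^{-1}|\leq e^{C\la}$. The return map of $u$ differs from $\Pi$ by at most $e^{(C-b)\la}$ in $C^1$.

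For large $b$, the contraction principle then gives a hyperbolic periodic orbit of $u$. By the equation of the trajectories, it lies within $e^{(C-b)\la}$ of $\ga$ in $C^m$. It is therefore the image of $\ga$ under a diffeomorphism supported in $K$ and exponentially close to the identity in $C^m$. Composing $\Phi$ with these diffeomorphisms finishes the proof.
\end{proof}

\section{A comment about the frequency}\label{S.comment}

We end by showing that Theorem~\ref{T.main} fails in any bounded range of frequencies.

\begin{proposition}\label{P.necessary}
There are disjoint tori $\Si_1,\Si_2$ with the following property. For every $\Lambda$ there is $\de>0$ such that, if $\Phi$ is a diffeomorphism with $\|\Phi-\id\|_{C^0}<\de$, then no nonzero solution of~\eqref{Beltrami} in $\RR^3$ with $|\la|\leq\Lambda$ is tangent to both $\Phi(\Si_1)$ and $\Phi(\Si_2)$.
\end{proposition}

\begin{proof}
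Let $\Si_2$ bound a solid torus of revolution $\Om$. Let $\Si_1\subset\Om$ be a smooth torus, bounding $\Om'$, which for each $i=1,2,3$ contains open pieces of infinitely many planes $\{x_i=\text{const}\}$ converging to a point. Such a torus is obtained by adding flat-topped bumps of rapidly decreasing heights to three flat portions of a torus. If an analytic field in $\Om$ is tangent to $\Si_1$, its $i$th component vanishes on infinitely many of these planes near the limit point. So the field is zero.

Suppose the claim fails. Then there are $\Phi_j\to\id$ in $C^0$ and fields $u_j$ of frequencies $\la_j\to\la$ that are tangent to both deformed tori. Normalize them in $L^2(\Om_j)$, where $\Om_j:=\Phi_j(\Om)$. The fields $U_j:=\mathbf 1_{\Om_j}u_j$ are divergence-free in $\RR^3$. A subsequence converges weakly in $L^2$, and locally uniformly in $\Om$, to a field $U$ that is supported in $\overline\Om$ and analytic in $\Om$. The fields $\mathbf 1_{\Phi_j(\Om')}u_j$ are also divergence-free, and they converge to $\mathbf 1_{\Om'}U$. So $U$ is tangent to $\Si_1$, and hence $U=0$.

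Let $A_j$ be the Biot--Savart potential of $U_j$, so that $\curl A_j=U_j$. By compactness, $A_j\to0$ in $L^2_{\rm loc}$. The field $u_j-\la_jA_j$ is irrotational in the solid torus $\Om_j$. It therefore equals $a_j\nabla\phi+\nabla f_j$, where $\phi$ is the angle around the axis of revolution, $a_j\in\RR$ and $f_j\in H^1(\Om_j)$. Computing the circulation along the core of $\Om$ shows that $a_j$ is bounded. Since $u_j$ is orthogonal to gradients in $\Om_j$,
\[
1=\int U_j\cdot(\la_jA_j+a_j\nabla\phi)\,dx\longrightarrow0\,,
\]
which is a contradiction.
\end{proof}

\end{document}
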